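\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\Pol}{\mathbf{Pol}}
\newcommand{\lw}{{\textstyle \bigwedge}}
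\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Frac}{Frac}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\theenumi}{\alph{enumi}}

\title{Noetherianity of GL-algebras of matrix growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is not known whether every finitely generated GL-algebra in characteristic zero is noetherian. We prove this for algebras, generated in arbitrary degrees, whose dimension grows no faster than that of one generic matrix, and for tensor products of such algebras. This covers every finitely generated subalgebra of the coordinate ring of infinite generic, symmetric or skew-symmetric matrices. As applications, we obtain (1) an equivariant Artin--Rees lemma, and (2) a bound, independent of the size of the matrix, on the degrees of the minimal relations and higher syzygies among the $t\times t$ minors of a generic matrix.
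\end{abstract}
\maketitle

\section{Introduction}\label{s:intro}
The structure theory of generic categories usually starts from a locally noetherian module category. In Ganapathy's axiomatic treatment \cite{gan26}, this is Property~(A11). For $\GL$-algebras, the hypothesis can fail in positive characteristic \cite{gan24}. Whether it always holds in characteristic zero is the main open question of the subject (see \cite{cds26}), although Draisma \cite{dra19} has proved its topological counterpart.

Apart from algebras whose partitions fit in a fixed hook, the published positive results concern a short list of polynomial rings generated in degrees at most two. They say little about finitely generated subalgebras of those rings, whose generators can have any degree and which can be very singular. The algebra generated by the $3\times 3$ minors of a generic matrix is already out of their reach. In this paper, we replace the restriction on the degrees of the generators by a restriction on growth.

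\subsection{Results}
Let $k$ be a field of characteristic zero. We allow several general linear groups to act, and we allow odd generators. Thus a $\GL$-algebra $A$ assigns a commutative superalgebra $A(V)$ to each tuple $V=(V_i)$ of super vector spaces. A \emph{quadric} is a simple polynomial functor of degree two: one of $\Sym^2V_i$, $\lw^2V_i$ and $V_i\otimes V_j$ with $i \neq j$, or a parity shift of one of these.

\begin{definition}
A finitely generated $\GL$-algebra $A$ is \emph{thin} if there are a quadric $Q$ and a constant $c$ such that, for all $V$,
\[ \dim A(V)\leq \dim_k Q(V)_{\bar 0}+c\,(1+\dim_k V).\]
The left side is the Krull dimension, and the subscript $\bar 0$ denotes the even part.
\end{definition}

If $L$ has finite length and degree $\leq 1$, then every finitely generated subquotient algebra of $\Sym(Q\oplus L)$ is thin. Our main theorem is:

\begin{theorem}\label{thm:main}
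Let $A$ be a quotient of a finite tensor product of thin algebras. The category of $A$-modules is locally noetherian.

Moreover, write $A$ as a quotient of a finitely generated polynomial $\GL$-algebra $\widetilde A$. Every finitely generated $A$-module has a resolution by finitely generated free modules $\widetilde A\otimes E_i$, where the partitions in $E_i$ have Durfee size $O(\sqrt i)$.
\end{theorem}

Rees algebras of thin algebras are again thin, so we obtain:

\begin{corollary}[Artin--Rees]\label{cor:AR}
Let $I$ be an ideal of a thin algebra, and let $N\subset M$ be finitely generated modules. There is a $c$ such that $N\cap I^nM=I^{n-c}(N\cap I^cM)$ for all $n\geq c$.
\end{corollary}

The next consequence does not mention group actions.

\begin{corollary}\label{cor:minors}
For all $t,i\geq 1$ there is an integer $d(t,i)$ with the following property. Let $B$ be the algebra generated by the $t\times t$ minors of a generic matrix of any size, and let $T\to B$ be its minimal presentation by a polynomial ring. Then $\Tor^T_i(B,k)$ vanishes in degrees $>d(t,i)$. In particular, the relations among the minors are generated in degrees bounded in terms of $t$ alone.

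The same holds for the Rees algebra of the ideal of minors, for minors of symmetric matrices, and for Pfaffians.
\end{corollary}

We prove the theorem by induction on the degree of the generators, starting from degree two (Section~\ref{s:two}). A minimal counterexample gives a domain $B$ generated by a single tensor, and there are two cases. In the first, some covariant of that tensor generically vanishes on a subspace of finite codimension. We make the subspace canonical (Section~\ref{s:generic}) and descend from a Grassmannian (Section~\ref{s:descent}). In the second, $B$ embeds in $\Sym(Q)$, and we compare it with $\Sym(Q)$ by filtering the latter by order of pole (Section~\ref{s:matrix}). The bound $O(\sqrt i)$ is what makes the first step work, so it must be carried through the whole induction.

\begin{remark}
We do not settle the general noetherianity question. Sections~\ref{s:tame}--\ref{s:descent} apply to arbitrary algebras. However, Section~\ref{s:matrix} needs the proper quotients of $\Sym(Q)$ to be bounded, which is false for a sum of two quadrics or for a cubic. Our proof also gives no explicit value for $d(t,i)$.
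\end{remark}

\subsection{Relation to other work}
\subsubsection{Noetherianity}
Snowden \cite{sno13} treated algebras generated in degree one. Nagpal--Sam--Snowden \cite{nss16,nss19} treated the symmetric algebras on $\Sym^2 V$, $\lw^2V$ and $V_1\otimes V_2$, and the exterior algebras on the first two. Sam--Snowden \cite{ss22} treated $\Sym(V\oplus\Sym^2V)$ and $\Sym(V\oplus\lw^2V)$. All of these are thin. Ganapathy's counterexample \cite{gan24} is $\Sym(\lw^2V)$ in characteristic two, so our hypothesis on $k$ cannot be dropped.

\subsubsection{Relations among minors}
Bruns--Conca--Varbaro \cite{bcv13} conjectured that the relations among the $t\times t$ minors are generated in degrees two and three. The case $t=2$ is proved in \cite{hpprs21}. As far as we know, no bound independent of the size of the matrix was available for $t\geq3$.

\subsubsection{Methods}
The strategy of separating torsion modules from the generic category, and of proving finiteness of $\Tor$ by bounding shapes, comes from \cite{nss16}. Lemmas~\ref{lem:ann} and~\ref{lem:nil}, and the use of super vector spaces to detect primes, are due to Snowden \cite{sno20} for algebras without odd generators. Elimination by shifting is Draisma's \cite{dra19}. Corollary~\ref{cor:shift} is a super version of the shift theorem of \cite{bdes23}, and the embedding in Lemma~\ref{lem:free} follows \cite{sno21}. Section~\ref{s:descent} is a variant of the geometric technique of \cite{wey03}, and the nilpotence argument in Proposition~\ref{prop:koszul} is a form of the ghost lemma \cite{kel65}. We prove the versions that we need.

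\subsection{Notation}
Extending scalars, we assume that $k$ is algebraically closed. Unadorned tensor products are over $k$. We suppress Koszul signs, and we do not distinguish a simple functor from its parity shift when this is harmless.

\section{Tame modules}\label{s:tame}
\subsection{Polynomial functors}
Fix a finite set of \emph{colours}. A \emph{space} is a finite-dimensional super vector space $V=\bigoplus V_i$ graded by the colours; linear maps preserve colour. The space $k^{m|m}$ has dimension $(m|m)$ in each colour. Let $\Pol$ be the category of polynomial functors from spaces to super vector spaces. It is semisimple, with simple objects $\bS_\lambda(V)=\bigotimes\bS_{\lambda^i}(V_i)$. The nonzero $\bS_\lambda(V)$ are pairwise non-isomorphic simple representations, and $\bS_\lambda(k^{m|m})=0$ exactly when some $\lambda^i$ contains an $(m+1)\times(m+1)$ square \cite{br87}.

The \emph{Durfee size} $\delta(E)$ is the least $m$ such that no simple summand of $E$ vanishes on $k^{m|m}$. We call $E$ \emph{bounded} if $\delta(E)<\infty$. The \emph{shift} of $E$ by a space $U$ is $(\Sh_UE)(V)=E(U\oplus V)$. We have
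\[\delta(E\otimes E')\leq\delta(E)+\delta(E'),\qquad \delta(E)\leq\sqrt{\deg E},\qquad \delta(\Sh_UE)\leq\delta(E).\]

Let $\bV$ be the union of the spaces $\bV_{\leq m}=k^{m|m}$, and let $\bV_{>m}$ be spanned by the remaining basis vectors. Write $\Sh_m$ for the shift by $\bV_{\leq m}$, and identify $(\Sh_mE)(\bV_{>m})$ with $E(\bV)$. Let $\fg$ be the finitary general linear Lie superalgebra of $\bV$. Subfunctors of $E$ correspond to $\fg$-stable subspaces of $E(\bV)$. Below, \emph{stable} means $\fg$-stable and $\bZ/2$-graded.

Suppose $E$ is homogeneous of degree $d$ and $x\in E(\bV_{\leq m})$. Let $\xi_j\in\fg$ send one basis vector of $\bV_{\leq m}$ to $w_j\in\bV_{>m}$ and kill the others. Then $\xi_1\cdots\xi_dx$ is the value at $(w_1,\ldots,w_d)$ of a map $V^{\otimes d}\to E$. If $x\neq0$, this map is nonzero for some choice of the $d$ basis vectors. We refer to this as \emph{polarization}.

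Algebras, ideals and modules are taken in $\Pol$, and algebras are commutative and finitely generated. The degree zero part $A_0$ of an algebra $A$ is an ordinary superalgebra. A \emph{form} of $A$ is a map $V_{i_1}\otimes\cdots\otimes V_{i_n}\to A$, of either parity. We write $\langle x\rangle$ for the ideal or submodule generated by $x$.

\subsection{Koszul homology}
Suppose $A$ is generated over $A_0$ by a finite length functor $P$ in positive degrees. For an $A$-module $M$, put $\Tor_i(M)=H_i(\lw^\bullet P\otimes M)$.

\begin{definition}
A module $M$, not necessarily finitely generated, is \emph{tame} if $\delta(\Tor_iM)=O(\sqrt{i+1})$. An algebra is \emph{tame} if all its finitely generated modules are tame.
\end{definition}

\begin{lemma}\label{lem:tame}\leavevmode
\begin{enumerate}
\item Tameness does not depend on $P$, and passes to summands. If two terms of a short exact sequence are tame, so is the third. If $0=M_{-1}\subset M_0\subset\cdots$ exhausts $M$ and $\bigoplus M_j/M_{j-1}$ is tame, so is $M$.
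\item Let $M$ be finitely generated and tame. Then each $\Tor_i(M)$ is finitely generated over $A_0$, and $M$ has a resolution by modules $A_0\otimes\Sym(P)\otimes E_i$ with $E_i$ of finite length and $\delta(E_i)=O(\sqrt{i+1})$.
\item The modules over a tame algebra form a locally noetherian category.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Redundant generators $P'$ act by zero after a change of variables over $A_0$. Adding them therefore tensors $\Tor_\bullet(M)$ with $\lw^\bullet P'$, and $\delta(\lw^jP')=O(\sqrt j)$. The other claims follow from long exact sequences and passage to colimits.

(b) The ring $A(k^{m|m})$ is noetherian, so $\Tor_i(M)(k^{m|m})$ is finitely generated over $A_0$. For $m$ large this evaluation detects all of $\Tor_i(M)$. Lift generators of $\Tor_0(M)$ to obtain a surjection $A_0\otimes\Sym(P)\otimes E_0\to M$, with kernel $M'$. There is an exact sequence $\Tor_1(M)\to\Tor_0(M')\to A_0\otimes E_0$, and $\Tor_i(M')=\Tor_{i+1}(M)$ for $i\geq1$. Iterating gives a resolution with $\delta(E_i)\leq\max_{j\leq i}\delta(\Tor_jM)$.

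(c) By (b), every finitely generated module is finitely presented.
\end{proof}

We also record a finite-dimensional fact.

\begin{lemma}\label{lem:reg}
Let $T$ be a finite-dimensional super vector space graded in degrees $1,\ldots,e$. Let $C$ be a finitely generated commutative superalgebra in degree zero, and $M$ a finitely generated graded $C\otimes\Sym(T)$-module. There is a $c$ such that $\Tor_j^{\Sym T}(M,k)$ vanishes in degrees $>ej+c$ for all $j$.
\end{lemma}
\begin{proof}
The odd part $T_{\bar1}$ generates a nilpotent ideal, so by filtering $M$ we may assume it acts by zero. The Koszul homology is then the tensor product of $\lw^\bullet T_{\bar1}$ with the Koszul homology of $T_{\bar0}$. The latter is finitely generated over $C$.
\end{proof}

\subsection{Minimal counterexamples}
\begin{lemma}\label{lem:ann}
If $h\in A(\bV)$ is even, $x\in M(\bV)$ and $hx=0$, then $\langle h^n\rangle\langle x\rangle=0$ for some $n$.
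\end{lemma}
\begin{proof}
By the Leibniz rule, $h^{j+1}\xi_1\cdots\xi_jx=0$ for all $\xi_1,\ldots,\xi_j\in\fg$. So some $h^n$ kills a translate $x'$ of $x$ that involves none of the basis vectors occurring in $h$. The two sets of basis vectors can be moved independently, so $h^nx'=0$ implies the claim.
\end{proof}

\begin{lemma}\label{lem:nil}
If $I$ is a finitely generated ideal and $I(\bV)$ consists of nilpotent elements, then $I$ is nilpotent.
\end{lemma}
\begin{proof}
We may assume $I$ is generated by a form $f$ with $n$ slots. Choose $m$ with $f(e_1,\ldots,e_n)^m=0$ for distinct basis vectors $e_i$ of all parities. Then the product of $m$ copies of $f$ vanishes once the $m$ arguments in each slot have been either symmetrized or antisymmetrized.

Let $x$ be the product of $m^{2^n}$ copies of $f$, evaluated on distinct even basis vectors, and suppose $x\neq0$. A partition of $j^2$ has a row or a column of length at least $j$. Hence a nonzero vector in a representation of $\fS_{j^2}$ survives the symmetrizer or the antisymmetrizer of some $j$-element subset. Apply this to the slots in turn, each time inside the set of factors chosen previously. An (anti)symmetrizer is a left multiple of the corresponding operator for any subset. So we find $m$ factors on which all $n$ slots can be (anti)symmetrized without killing $x$, a contradiction.
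\end{proof}

A nonzero algebra is a \emph{domain} if any product of two nonzero ideals is nonzero. An ideal is \emph{prime} if the quotient by it is a domain.

\begin{lemma}\label{lem:minimal}
Let $\cG$ be a set of finitely generated ideals of $A$ that contains $A$, is closed under products, and contains every ideal containing one of its members. If $0\notin\cG$, then there is a prime $\fp\notin\cG$ such that all larger ideals lie in $\cG$.
\end{lemma}
\begin{proof}
Let $\rad I$ be the largest ideal whose value on $\bV$ consists of elements nilpotent modulo $I(\bV)$. It is determined by the zero locus of $I(\bV)$ in the spectrum of $A(\bV)_{\rm red}$. This ring is a finitely generated polynomial $\GL_\infty$-algebra in the ordinary sense, with $\GL_\infty$ acting diagonally on all colours and both parities. Draisma's theorem \cite{dra19} says that the $\GL_\infty$-stable closed subsets of its spectrum satisfy the descending chain condition.

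We may therefore choose $I\notin\cG$ with $\fp=\rad I$ maximal. If $\fp\in\cG$, then some power of $\fp$ lies in $I$ by Lemma~\ref{lem:nil}, which is impossible. Ideals larger than $\fp$ lie in $\cG$ by maximality. So do their products, and hence $\fp$ is prime.
\end{proof}

The lemma applies to the set of ideals $I$ such that $A/I$ is tame. Indeed, such an $I$ is finitely generated by Lemma~\ref{lem:tame}(b), and a module killed by $IJ$ is an extension of a module killed by $I$ by one killed by $J$.

\section{The generic point of a domain}\label{s:generic}
Throughout this section, $B$ is a domain.

\subsection{The generic ring}
By Lemma~\ref{lem:ann}, the nilradical of $B(\bV)$ is a prime ideal in the usual sense. Let $\cK=\cK_B$ be the localization of $B(\bV)$ at it, and let $\fn$ be the maximal ideal of $\cK$. By Lemma~\ref{lem:nil}, every nonzero ideal of $B$ contains a non-nilpotent element. It follows that $B(\bV)\subset\cK$, and that $\cK$ has no stable ideals other than $0$ and $\cK$. Put $M_\cK=\cK\otimes_{B(\bV)}M(\bV)$ and $\bV_\cK=\cK\otimes\bV$.

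\begin{lemma}\label{lem:basis}
Let $N$ be a $\cK$-module with a compatible action of $\fg$. Homogeneous generators of $N$ that are independent in $N/\fn N$ form a basis. In particular, $N$ is free if it is finitely generated.
\end{lemma}
\begin{proof}
The coefficients of the relations among the generators generate an ideal $J\subset\fn$. Applying $\xi\in\fg$ to a relation shows that $J$ is stable, so $J=0$.
\end{proof}

Let $Z$ be any algebra. A $Z\otimes B$-module $M$ is \emph{torsion} if $M_\cK=0$. By Lemma~\ref{lem:ann}, a finitely generated torsion module is killed by a nonzero ideal of $B$.

\begin{lemma}\label{lem:kernel}
Assume all finitely generated torsion $Z\otimes B$-modules are tame. Let $M\to M'$ be a surjection with torsion kernel, where $M$ is finitely generated and $M'$ is tame. Then $M$ is tame.
\end{lemma}
\begin{proof}
The module $M'$ is finitely presented. So the kernel is finitely generated, and hence tame.
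\end{proof}

\subsection{Shifting}
\begin{proposition}\label{prop:free}
Let $M$ be a finitely generated $B$-module. There are $m$ and a non-nilpotent even $h\in B(\bV_{\leq m})$ such that $(\Sh_mM)[1/h]$ is a free module over $(\Sh_mB)[1/h]$.
\end{proposition}
\begin{proof}
Consider $m$, $h$ and a finite length functor $E'\oplus E''$ generating $(\Sh_mM)[1/h]$, with the following property: a basis of $E''(\bV_{>m})$ is independent in $M_\cK/\fn M_\cK$ modulo the span of $E'(\bV_{>m})$. Such data exist with $E''=0$. Choose them so that $E'$ is minimal, comparing the numbers of simple summands lexicographically from the highest degree down.

Suppose $E'\neq0$, and let $E'_d$ be its top degree part. If a basis of $E'_d(\bV_{>m})$ is independent modulo $\fn$ and the lower degree part of $E'$, we can move $E'_d$ into $E''$. Otherwise, some relation among the generators has a non-nilpotent coefficient on $E'_d$. Increase $m$ so that this relation is supported on $\bV_{\leq m}$, replacing $E'$ and $E''$ by their shifts. This does not change $E'_d$. Now polarize the relation $d$ times and project onto a suitable simple summand of $V^{\otimes d}$. After inverting a non-nilpotent coefficient in $B(\bV_{\leq m})$, the resulting relation expresses a simple summand of $E'_d$ in terms of the other generators, so we may delete that summand.

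In both cases $E'$ decreases. Thus $E'=0$, and Lemma~\ref{lem:basis} finishes the proof.
\end{proof}

\begin{corollary}\label{cor:shift}
There is a non-nilpotent even $h\in B(\bV)$ such that, for all large $m$,
\[(\Sh_mB)[1/h]\cong C\otimes\Sym(P'),\]
where $C=B(\bV_{\leq m})[1/h]$ and $P'$ has finite length and positive degrees.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop:free} to the module of differentials of $B$, and put $B'=(\Sh_mB)[1/h]$. Then $\Omega_{B'/C}$ is the quotient of the free module $\Omega_{B'/k}$ by the submodule generated in degree zero, so it is free. Hence $B'_+/(B'_+)^2\cong C\otimes P'$ for some $P'$.

Lift $P'$ to $B'_+$. By the graded Nakayama lemma, $P'$ generates $B'$ over $C$ and its differentials form a basis of $\Omega_{B'/C}$. So the partial derivatives of a relation are again relations. A nonzero relation of least degree would therefore be constant, which is absurd. The conclusion persists under further shifts.
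\end{proof}

\subsection{Linear forms}
The degree one elements of $\Sh_mB$ are $\cK$-valued linear forms on $\bV_{>m}$. Let $W_m=W_m(B)\subset\cK\otimes\bV_{>m}$ be their common kernel. These modules decrease with $m$. For $m$ large, $W_m$ is cut out by the finitely many independent linear forms in the functor $P'$ above, so $\bV_\cK/W_m$ is free of finite rank. We only consider such $m$.

The Leibniz rule shows that for each $\xi\in\fg$ and each $m$, we have $\xi W_l\subset W_m$ for $l\gg0$. All submodules of $\bV_\cK$ below are sums of their coloured parts.

\begin{proposition}\label{prop:canonical}
Suppose a form $\phi$ of $B$ vanishes when all its arguments lie in $W_m$. Then there is a stable submodule $Y\subset\bV_\cK$, with $\bV_\cK/Y$ free of finite rank, such that $\phi$ vanishes when all its arguments lie in $Y$.
\end{proposition}
\begin{proof}
Let $\phi$ have $n$ slots. Suppose that $Y\supset W_m$ is stable and that $\phi(Y^j,W_m^{n-j})=0$. For $j=0$, this holds with $Y=\bV_\cK$. Define $Y'\subset Y$ by replacing the part of $Y$ in the colour of slot $j+1$ with the set of its elements $v$ such that
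\[\phi(Y^j,v,W_l^{\,n-j-1})=0\quad\text{for some }l.\]
Then $Y'\supset W_m$, and $Y'$ is stable by the Leibniz rule. By Lemma~\ref{lem:basis}, $\bV_\cK/Y'$ is free of finite rank. So $Y'/W_m$ is a summand of $\bV_\cK/W_m$, and is finitely generated. Therefore a single $l\geq m$ works for all $v$. Replace $(Y,m,j)$ with $(Y',l,j+1)$, and continue until $j=n$.
\end{proof}

\section{Descent from a Grassmannian}\label{s:descent}
\subsection{Polynomial induction}
Fix a space $K$ of total dimension $r$. Consider the category whose objects are the spaces $V=X\oplus K$, and whose morphisms $X\oplus K\to X'\oplus K$ are the linear maps sending $X$ into $X'$. Let $\cP$ be the category of polynomial functors on it. Its objects are polynomial representations of a parabolic subgroup, and in each degree $\cP$ is the module category of a finite-dimensional superalgebra. We regard $X$ as a subfunctor of $V$, and $K$ as the quotient.

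On restricting to block diagonal maps, an object $N$ of $\cP$ becomes a polynomial functor of $X$ with a commuting polynomial action of $\GL(K)$. We write $\delta(N)$ for its Durfee size in $X$. Call $\alpha$ \emph{admissible} if $\bS_\alpha K\neq0$; this implies $\delta(\bS_\alpha)\leq r$. The simple objects of $\cP$ are the $\bS_\alpha K\otimes\bS_\beta X$ with $\alpha$ admissible.

Let $\Ind\colon\cP\to\Pol$ be right adjoint to restriction. Given a polynomial functor $G$ of two variables, let $G^\flat$ be obtained from it by discarding the inadmissible summands in the first variable.

\begin{lemma}\label{lem:projinj}\leavevmode
\begin{enumerate}
\item The objects $\bS_\alpha V\otimes\bS_\beta X$ with $\alpha$ admissible are projective generators of $\cP$.
\item The injectives of $\cP$ are the objects $G(K,V)$, and $\Ind G(K,V)=G^\flat(V,V)$. In particular, if $J$ is injective and $E\in\Pol$, then $E\otimes J$ is injective and $\Ind(E\otimes J)=E\otimes\Ind J$.
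\end{enumerate}
\end{lemma}
\begin{proof}
The representable projectives are the divided powers of $\Hom(K,V)\oplus\Hom(X_0,X)$, so (a) follows from Cauchy's formula.

The natural map $V\to K\oplus V$ gives a bijection between maps $N\to G(K,V)$ in $\cP$ and maps $N\to G(K,X)$ compatible with block diagonal maps. The latter live in a semisimple category, so the objects $G(K,V)$ are injective and cogenerate. Now take $N$ to be the restriction of $E\in\Pol$. The second set of maps is then the set of maps $E(V'\oplus V'')\to G^\flat(V',V'')$ of functors of two variables, which is $\Hom(E,G^\flat(V,V))$.
\end{proof}

The following estimate plays the role of Bott's theorem.

\begin{proposition}\label{prop:amplitude}
There is a constant $c$ such that, for all $N\in\cP$,
\[\delta(\rR^j\Ind N)\leq\delta(N)+r,\qquad\text{and}\qquad \rR^j\Ind N=0\ \text{ for } j>c\,(\delta(N)+1).\]
\end{proposition}
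\begin{proof}
By d\'evissage, we may take $N=\bS_\alpha K\otimes\bS_\beta X$. The Schur complex of $V\to K$ gives an injective resolution of $N$, whose $j$-th term is
\[\bigoplus_{|\nu|=j}\bS_\alpha K\otimes\bS_{\nu'}K\otimes\bS_{\beta/\nu}V.\]
Only $\nu$ with $\nu'$ admissible contribute. By Lemma~\ref{lem:projinj}(b), if $\bS_\lambda$ occurs in $\rR^j\Ind N$, then
\begin{equation}\label{eq:compare}
|\delta(\bS_\lambda)-\delta(\bS_\beta)|\leq r.
\end{equation}
This proves the first claim.

Next we show that for each $s$, there is a bound on the $j$ with $\rR^j\Ind N\neq0$ that holds for all $\alpha$ and all $\beta$ with $\delta(\bS_\beta)\leq s$. Write $V*W=\bigoplus V_i\otimes W_i$, and put $U=k^{r|r}$ and $W=k^{s|s}$. All the simples in question are summands of $\Sym(K*U)\otimes\lw(X*W)$. This object has the injective resolution
\[\Sym(K*U)\otimes\Sym^\bullet(K*W)\otimes\lw(V*W).\]
Applying $\Ind$ gives the Koszul complex over $\Sym(V*W)$ of the admissible quotient $M$ of $\Sym(V*U)\otimes\Sym(V*W)$. Grade $M$ by its degree in $W$. Then the $j$-th derived functor is $\bigoplus_i\Tor_i^{\Sym(V*W)}(M,k)_{i+j}$. The complex has Durfee size at most $r+s$, so we may evaluate it on $k^{r+s|r+s}$. Lemma~\ref{lem:reg} with $e=1$ now gives the bound.

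We have $\Ext^j_\cP(\bS_\lambda V,N)=\Hom(\bS_\lambda,\rR^j\Ind N)$. So by \eqref{eq:compare} and the previous paragraph, there is a common bound $c_0$ for the projective dimensions of the objects $\bS_\gamma V$ with $\delta(\bS_\gamma)\leq r+1$. Tensoring with $\bS_\beta X$ preserves projectives. If $\alpha$ is admissible, the summands of $\bS_\alpha\otimes\Sym^nV_i$ and of $\bS_\alpha\otimes\lw^nV_i$ have Durfee size at most $r+1$. By Lemma~\ref{lem:projinj}(a), tensoring with $\Sym^nV_i$ or $\lw^nV_i$ therefore raises projective dimension by at most $c_0$.

Finally, $\bS_\lambda$ is a summand of a tensor product of such powers, with at most $2\delta(\bS_\lambda)$ factors in each colour. So $\bS_\lambda V$ has projective dimension $O(\delta(\bS_\lambda))$. Together with \eqref{eq:compare}, this proves the second claim.
\end{proof}

\subsection{The descent theorem}
Let $B$ be a domain, and let $\phi$ and $Y$ be as in the conclusion of Proposition~\ref{prop:canonical}. Choose basis vectors of $\bV$ that give a basis of $\bV_\cK/Y$. Let $K$ be their span, and let $\bX$ be the span of the other basis vectors. Then $Y$ has a basis $e-\rho(e)$, where $e$ runs over the basis of $\bX$ and $\rho(e)\in\cK\otimes K$.

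Let $\cY\subset B\otimes V$ be the submodule whose value on $\bV$ is the preimage of $Y$. Let $\fj\subset B(V)$ be the ideal generated by $\phi(X,\ldots,X)$ and by the coefficients of the image of $\cY(V)\to B(V)\otimes K$. The quotient $O=B(V)/\fj$ is an algebra in $\cP$. If $N$ is an $O$-module, then $\Ind N$ is a $B$-module.

\begin{lemma}\label{lem:generic}
The functor $N\mapsto(\Ind N)_\cK$ is exact on $O$-modules. For every $B$-module $M$, the unit $M\to\Ind(O\otimes_BM)$ has torsion kernel and cokernel.
\end{lemma}
\begin{proof}
Let $t\colon\bX\to T\otimes K$ be the universal linear map, with $T$ the polynomial superalgebra on its entries. Let $g$ be the automorphism of $T\otimes\bV$ that fixes $K$ and sends $e\in\bX$ to $e+t(e)$. Put $N^\natural=T\otimes N(\bV)$, and let $\epsilon\colon\Ind N\to N$ be the counit. Define
\[\iota\colon(\Ind N)(\bV)\to N^\natural,\qquad s\mapsto\epsilon(gs).\]
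This is $B(\bV)$-linear if $b\in B(\bV)$ acts on $N^\natural$ through $gb$.

The map $\iota$ is injective. Indeed, $\fg$ is the sum of the parabolic subalgebra, which preserves $\ker\epsilon$, and of the algebra of maps $\bX\to K$. So if $\iota(s)=0$, the Poincar\'e--Birkhoff--Witt theorem shows that $\epsilon$ kills the subfunctor generated by $s$. This subfunctor is zero by adjunction.

Applying $g^{-1}$ identifies $O^\natural$ with $(T\otimes B(\bV))/g^{-1}(\fj)$. Since $\cY$ is stable, after tensoring with $\cK$ the second family of generators of $\fj$ gives the equations $t(e)=\rho(e)$. Modulo these we have $g^{-1}\bX\subset Y$, so the first family vanishes. Thus $\cK\otimes O^\natural=\cK$, and likewise $\cK\otimes(O\otimes_BM)^\natural=M_\cK$.

It remains to show that $\cK\otimes\iota$ is surjective, since $N\mapsto\cK\otimes N^\natural$ is exact. By Lemma~\ref{lem:projinj}(a), we may assume $N=O\otimes V^{\otimes a}\otimes X^{\otimes b}$. The definition of $\fj$ gives a map $\cY\to O\otimes X$, and hence a map $V^{\otimes a}\otimes\cY^{\otimes b}\to\Ind N$. The specialization of $g$ at $t=\rho$ carries $Y$ onto $\cK\otimes\bX$. So the image of this map generates $\cK\otimes N^\natural$.
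\end{proof}

\begin{theorem}\label{thm:descent}
In the above situation, let $Z$ be an algebra. Assume that
\begin{enumerate}
\item all finitely generated torsion $Z\otimes B$-modules are tame, and
\item the algebra $\Sh_KZ\otimes\bigl(\Sh_KB/\langle\phi(X,\ldots,X)\rangle\bigr)$, in the variable $X$, is tame.
\end{enumerate}
Then $Z\otimes B$ is tame.
\end{theorem}
\begin{proof}
Put $A=Z\otimes B$, with generators $P$ over $A_0$. Let $M$ be a finitely generated $A$-module, and put $N=O\otimes_BM$. Let $\cH_n\in\cP$ be the $n$-th Koszul homology of $P(V)$ acting on $N$.

Write $P(V)=P(K)\oplus P^+$, where $P^+$ has positive degrees in $X$. By (b) and Lemma~\ref{lem:tame}, the $n$-th Koszul homology of $P^+$ on $N$ is finitely generated over $A(K)$ and has Durfee size $O(\sqrt{n+1})$. Taking further homology with respect to $P(K)$, we see that $\cH_n$ is finitely generated over $A_0$ and that $\delta(\cH_n)=O(\sqrt{n+1})$.

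Choose an injective resolution $I^\bullet$ of $N$ over $Z\otimes O$. Its terms are injective in $\cP$, because the forgetful functor has an exact left adjoint. So the complex of $A$-modules $J^\bullet=\Ind I^\bullet$ computes $\rR\Ind N$. By Lemma~\ref{lem:generic}, $H^j(J)$ is torsion for $j>0$.

Let $T_i$ be the $i$-th homology of the total complex of $\lw^\bullet P\otimes J^\bullet$. In each polynomial degree only finitely many exterior powers occur, so both spectral sequences converge. By Lemma~\ref{lem:projinj}(b), $T_i$ is filtered by subquotients of the objects $\rR^j\Ind\cH_{i+j}$. Each of these is finitely generated over $A_0$, as one sees from finite length projective resolutions of the objects $\bS_\lambda V$. By Proposition~\ref{prop:amplitude}, such an object vanishes unless
\[j\leq c'\sqrt{i+j+1},\]
for a fixed $c'$. This forces $i$ to be bounded below, and $i+j=O(|i|+1)$. Consequently $T_i=0$ for $i\ll0$, each $T_i$ is finitely generated over $A_0$, and $\delta(T_i)=O(\sqrt{|i|+1})$.

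Now use the other spectral sequence. Say $T_{-j}=0$ for $j>j_0$. If some $H^j(J)$ with $j>j_0$ were nonzero, consider the least polynomial degree in which this happens. In that degree, $\Tor_0(H^j(J))$ is nonzero and receives no differentials, so $T_{-j}\neq0$. This is a contradiction, so $J$ has bounded cohomology.

If $H^j(J)$ is the top cohomology, then $\Tor_0(H^j(J))=T_{-j}$, so $H^j(J)$ is finitely generated. When $j>0$ it is tame by (a), and truncating it preserves the three properties of the $T_i$. By descending induction, $H^0(J)=\Ind N$ is finitely generated and tame. The cokernel of $M\to\Ind N$ is torsion, and hence tame. So the image is tame, and Lemma~\ref{lem:kernel} shows that $M$ is tame.
\end{proof}

\section{The base of the induction}\label{s:two}
In this section, we treat algebras generated in degrees at most two. We begin with two lemmas that hold in all degrees.

\begin{lemma}\label{lem:free}
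Let $B=C\otimes\Sym(P)$, where $C$ is an ordinary integral domain in degree zero and $P$ has positive degrees. If all finitely generated torsion $B$-modules are tame, then $B$ is tame.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:free}, a finitely generated module $M$ maps with torsion kernel to a free $(\Sh_mB)[1/h]$-module. After tensoring over $C$ with $\Frac(C)$, the target is free over $\Frac(C)\otimes\Sym(P)$. Clearing denominators, we find that $M$ maps with torsion kernel to a finitely generated free $B$-module.

We show by induction on $n$ that modules generated by a finite length functor of degree $\leq n$ are tame. By filtering, we may assume $M=(B\otimes\bS_\lambda)/N$ with $|\lambda|=n$ and $N\neq0$. A nonzero map $B\otimes\bS_\lambda\to B\otimes\bS_\mu$ with $|\mu|\geq n$ is multiplication by an element of $C$, so it does not kill $N$. Hence $M$ maps with torsion kernel to some $B\otimes E$ with $\deg E<n$. The cokernel is tame by induction, so the image is tame. Now apply Lemma~\ref{lem:kernel}.
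\end{proof}

If $B$ is a domain and $u\in\cK$ is even and $\fg$-invariant, then $B[u]\subset\cK$ is a domain with the same generic ring.

\begin{lemma}\label{lem:invariant}
Assume all finitely generated torsion $B$-modules are tame. Then the same holds for $B[u]$. If moreover $B[u]$ is tame, then so is $B$.
\end{lemma}
\begin{proof}
Let $N$ be a $B[u]$-module generated by a finitely generated $B$-submodule $N_0$, and put $N_j=N_0+\cdots+u^jN_0$. The module $N_1/N_0$ is finitely generated and torsion. All its quotients are tame, so it is noetherian. The surjections $u\colon N_j/N_{j-1}\to N_{j+1}/N_j$ are therefore eventually bijective. By Lemma~\ref{lem:tame}(a), $N/N_0$ is tame.

If $N$ is torsion, then $N_0$ is tame, and so $N$ is tame. For the second claim, let $M$ be a finitely generated $B$-module. Take $N=B[u]\otimes_BM$, let $N_0$ be the image of $M$, and apply Lemma~\ref{lem:kernel}.
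\end{proof}

\begin{lemma}\label{lem:relation}
Let $B$ be a domain that is a proper quotient of $B_0\otimes\Sym(P)$, where $P$ lies in degrees one and two. There are a simple functor $\bS_\lambda$ and a nonzero homogeneous invariant $u\in\cK\otimes\Hom(\bS_\lambda,P)$ with the following property. The $\cK$-valued form defined by $u$ is zero if $|\lambda|=1$, and vanishes on some $W_m\times W_m$ if $|\lambda|=2$.
\end{lemma}
\begin{proof}
Let $F$ be a nonzero relation of least degree, and let $d$ be the largest degree of a variable occurring in it. The nonzero partial derivatives of $F$ are nonzero in $B$. Put $H=\Hom(V^{\otimes d},P)$, and let $\phi_u$ be the form defined by $u\in\cK\otimes H$.

Polarizing $F$ $d$ times gives a nonzero $u$ such that, on some $\bV_{>m}$, the form $\phi_u$ is zero if $d=1$, and is a sum of products of degree one elements of $\Sh_mB$ if $d=2$. Let $\cU\subset\cK\otimes H$ consist of those $u$ such that, for some $m$, the form $\phi_u$ vanishes on $\bV_{>m}$ (if $d=1$) or on $W_m\times W_m$ (if $d=2$). This is a nonzero stable submodule, so it is a summand by Lemma~\ref{lem:basis}. The vectors of a reduced echelon basis of $\cU$ are invariant, since their derivatives lie in $\cU$ and vanish at the pivots.

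Restrict one such vector to a simple summand of $V^{\otimes d}$ on which it is nonzero. When $d=1$, an invariant form that vanishes on $\bV_{>m}$ is zero.
\end{proof}

\begin{proposition}\label{prop:two}
Every algebra generated in degrees $\leq2$ is tame.
\end{proposition}
\begin{proof}
Let the algebra be generated over its degree zero part by $P$. We use induction on the number of simple summands of $P$ of degree two, and then on the number of degree one. By Lemma~\ref{lem:minimal}, it suffices to treat a domain $B$ whose finitely generated torsion modules are tame. Then $B_0$ is an ordinary integral domain. If $B=B_0\otimes\Sym(P)$, apply Lemma~\ref{lem:free}.

Otherwise, take $u$ as in Lemma~\ref{lem:relation}. Nonzero homogeneous invariants of $\cK$ generate stable ideals, so they are even units. We may thus scale $u$ so that one of its coordinates is $1$. By Lemma~\ref{lem:invariant}, we may adjoin the other coordinates to $B_0$. After a linear change of generators over $B_0$, the form $\phi$ defined by $u$ corresponds to a simple summand of $P$.

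If this summand has degree one, it maps to zero in $B$, and we can omit it. If it has degree two, apply Proposition~\ref{prop:canonical} and Theorem~\ref{thm:descent} with $Z=k$. Shifting adds only generators of degrees zero and one. So the algebra in hypothesis (b) has one fewer generating quadric, and is tame by induction.
\end{proof}

\section{Subalgebras of a matrix algebra}\label{s:matrix}
Throughout this section, $Q$ is a quadric and $S=\Sym(Q)$. This is a domain. Put $S_j=\Sym^j(Q)$, and let $q$ be the tautological bilinear form of $S$.

\subsection{Koszul homology of a nonzero ideal}
The first lemma is known \cite{nss16,nss19}.

\begin{lemma}\label{lem:bounded}
Every proper quotient of $S$ is bounded.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:two}, a nonzero ideal contains a product of nonzero primes. So it suffices to treat a proper quotient $B$ that is a domain. By Lemma~\ref{lem:relation}, the form $q$ has finite rank over $\cK_B/\fn$. It therefore factors through a finite-dimensional space $U$ over that field. Every $\bS_\mu\subset B$ contains a non-nilpotent element, so $\bS_\mu(U)\neq0$.
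\end{proof}

\begin{lemma}\label{lem:linear}
If $H$ is a bounded quotient of $S$, then $\deg\Tor^S_i(H,k)=O(i+1)$.
\end{lemma}
\begin{proof}
Let $U=k^{s|s}$ with $s=\delta(H)$. A simple summand $\bS_\nu$ of $\Tor_i^S(H,k)$ occurs in $H\otimes\lw^iQ$. So $\bS_\nu(U\oplus V)$ is nonzero in $V$-degree $2i$.

Let $H_v$ be the part of $H(U\oplus V)$ of $V$-degree $v$. Taking Koszul homology with respect to $Q(U)$ first, we see that it suffices to bound the total degree of $\Tor_j^{S(U)}(H_v,k)$ by $O(j+v+1)$. As a functor of $V$, this has Durfee size at most $s$, so we may put $V=U$. By Lemma~\ref{lem:reg}, $H(U\oplus U)$ has a bigraded free resolution over $S(U\oplus U)$ whose $j$-th term is generated in total degrees $\leq2j+c$. Its part of $V$-degree $v$ is a free resolution of $H_v$ over $S(U)$, whose $j$-th term is generated in total degrees $\leq2j+c+2v$.
\end{proof}

\begin{proposition}\label{prop:koszul}
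Let $P\subset S_+$ be nonzero of finite length, and let $A$ be an algebra. A finitely generated tame $A\otimes S$-module $N$ is also tame as an $A\otimes\Sym(P)$-module.
\end{proposition}
\begin{proof}
Let $\cA=\lw^\bullet P\otimes S$ be the Koszul algebra, and put $I=PS$. Resolve $N$ as in Lemma~\ref{lem:tame}(b). The $n$-th Koszul homology of $N$ over $A\otimes\Sym(P)$ is then filtered by subquotients of $A_0\otimes H_i(\cA)\otimes E_j$ with $i+j=n$. So it suffices to show that $\delta(H_i\cA)=O(\sqrt{i+1})$.

Let $F\to I$ be a minimal free resolution over $S$. By Lemmas~\ref{lem:bounded} and~\ref{lem:linear}, $F_j$ is generated in degrees $O(j+1)$. In the rest of this proof, tensor products of complexes are over $S$. The map $F\to S$ gives a tower
\[\cdots\to\cA\otimes F^{\otimes2}\to\cA\otimes F\to\cA.\]
The composite $F\to S\to\cA$ lands in the kernel of $\cA\to H_0(\cA)=S/I$. It is therefore homotopic to a map into the truncation $\tau_{\geq1}\cA$. Using the multiplication of $\cA$, we see that $\cA\otimes F^{\otimes(i+1)}\to\cA$ is homotopic to a map landing in homological degrees $>i$. So it is zero on $H_i$.

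It follows that $H_i(\cA)$ is filtered by subquotients of the $i$-th homology of the first $i+1$ cones in the tower. These cones are quasi-isomorphic to $\cA\otimes F^{\otimes a}\otimes S/I$ with $a\leq i$. In homological degree $i$, such a complex is a free $S/I$-module generated in degrees $O(i+1)$. Since $S/I$ is bounded, its Durfee size is $O(\sqrt{i+1})$.
\end{proof}

\subsection{Comparison with the matrix algebra}
Let $P\subset S_n$ be a simple subfunctor with $n\geq2$, and let $D\subset S$ be the subalgebra it generates. Then $D$ is a domain, and $\cK_D\subset\cK_S$. We first show that $D$ is birational to the $n$-th Veronese subalgebra of $S$.

\begin{lemma}\label{lem:birational}
We have $S_n(\bV)\subset\cK_D$.
\end{lemma}
\begin{proof}
Let $f$ be a nonzero form with values in $P$. It is a linear combination of products of $n$ values of $q$, indexed by the perfect matchings of its $2n$ slots. Number the slots so that $\{1,2\}$ belongs to a matching that occurs, and write
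\[f(v,v',\tau)=q(v,v')\,g(\tau)+(\text{terms in which }v\text{ and }v'\text{ are both paired with entries of }\tau).\]
Here $g$ is a nonzero form of $S$. If the entries of $\tau$ are all orthogonal to $v$, or all orthogonal to $v'$, then
\begin{equation}\label{eq:extract}
f(v,v',\tau)=q(v,v')\,g(\tau).
\end{equation}

Over $\cK_S/\fn$, the form $q$ is generic. So its restriction to a graded subspace of finite codimension has infinite rank in each parity. After extending the field, every form of the same type on a finite-dimensional space is a pullback of this restriction. Since $g$ takes non-nilpotent values, it does not vanish on such a subspace. In particular, for every large $m$, we can choose $\tau$ with entries in $W_m(S)$, or with entries in $W_m(D)$, so that $g(\tau)$ is a unit.

Fix a finite set $\Sigma$ of basis vectors. Choose $\tau$ with entries in $W_m(S)$ for $m$ large, so that they are orthogonal to $\Sigma$. By \eqref{eq:extract}, for $v\in\Sigma$ the linear forms $q(v,-)$ and $q(-,v)$ are $\cK_S$-linear combinations of finitely many forms obtained from $f$ by filling all slots but one with basis vectors. Hence $W_l(D)$ is orthogonal to $\Sigma$ for $l\gg0$.

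Now choose $\tau$ with entries in $W_l(D)$. By \eqref{eq:extract} again, $q(v,v')g(\tau)\in\cK_D$ for all $v,v'\in\Sigma$. Fix a non-nilpotent entry $y$ of $q$. Since $\Sigma$ is arbitrary, $x/y\in\cK_D$ for every entry $x$ of $q$. If $p\in P(\bV)$ is non-nilpotent, then $p/y^n$ is a unit of $\cK_D$. So $y^n\in\cK_D$, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:pure}
Let $Z$ be an algebra. Assume that $Z\otimes S$ is tame, and that $Z\otimes(D/\fc)\otimes S$ is tame for every nonzero ideal $\fc\subset D$. Then $Z\otimes D$ is tame.
\end{theorem}
\begin{proof}
The second hypothesis implies that finitely generated torsion $Z\otimes D$-modules are tame. Let $M$ be a finitely generated $Z\otimes D$-module, and put $N=M\otimes_DS$. By the first hypothesis and Proposition~\ref{prop:koszul}, $N$ is tame over $Z\otimes D$.

Let $N_j\subset N$ be the image of $M\otimes(S_0\oplus\cdots\oplus S_j)$. The associated graded $\bigoplus N_j/N_{j-1}$ is a finitely generated module over $Z\otimes D\otimes S$, where $D$ preserves the grading and $Q\subset S$ raises it by one. The copy of $P$ in the last factor acts by zero, because $PN_j\subset N_j$.

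By Lemma~\ref{lem:birational}, there is a nonzero ideal $\fc\subset D$ with $\fc S_n\subset D$. Then $\fc N_j\subset N_{j-n}$ for $j\geq n$. So
\[G=\bigoplus_{j\geq n}N_j/N_{j-1}\]
is a finitely generated $Z\otimes(D/\fc)\otimes S$-module, and is tame. By Proposition~\ref{prop:koszul}, it is tame over $Z\otimes D\otimes\Sym(P)$. The last copy of $P$ acts by zero, so $G$ is tame over $Z\otimes D$. By Lemma~\ref{lem:tame}(a), so is $N/N_{n-1}$, and hence so is $N_{n-1}$.

The grading of $S$ induces a $\bZ/n$-grading of $N$, and $N_0$ is the degree zero part of $N_{n-1}$. Thus $N_0$ is tame. By Lemma~\ref{lem:birational}, the surjection $M\to N_0$ has torsion kernel. Lemma~\ref{lem:kernel} finishes the proof.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}
Quotients, shifts and finitely generated subalgebras of thin algebras are thin. We call an algebra \emph{cyclic of degree $d$} if it is generated by a single simple functor of degree $d$.

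\begin{lemma}\label{lem:dichotomy}
Let $B\neq k$ be a thin domain that is cyclic of degree $d\geq3$. One of the following holds:
\begin{enumerate}
\item some nonzero form of $B$ vanishes when all its arguments lie in $W_m$, for some $m$;
\item $B$ is isomorphic to one of the algebras $D$ of Section~\ref{s:matrix}.
\end{enumerate}
\end{lemma}
\begin{proof}
By Corollary~\ref{cor:shift}, $B$ maps to $B'=C\otimes\Sym(P')$, and $\dim_kP'(V)_{\bar0}\leq\dim B(\bV_{\leq m}\oplus V)$. Let $Q_0$ be the quadric witnessing that $B$ is thin. The inequality shows that $P'$ has degree at most two. Letting the dimensions in the different colours vary, we see that every quadric in $P'$ involves the same colours as $Q_0$. On $k^{N|N}$, the even parts of all such quadrics have the same dimension up to $O(N)$. Hence $P'=L\oplus Q$, where $L$ has degree one and $Q$ is zero or a quadric.

Consider the map $\pi\colon B\to C_{\rm red}\otimes\Sym(Q)$ that kills $L$. Suppose a nonzero form lies in $\ker\pi$. The nilradical of $C$ is nilpotent, so a product of enough copies of this form takes values in $LB'$. The product is nonzero because $B$ is a domain, and it vanishes on $W_m$. This is (a).

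Suppose instead that $\pi$ is injective. Then $Q\neq0$, and each $\Sym^n(Q)$ is multiplicity free \cite[\S I.4, \S I.5]{mac95}. So $\pi$ sends the generators of $B$ to $c\otimes P$, for some simple $P\subset\Sym^{d/2}(Q)$ and some nonzero $c$ in the integral domain $C_{\rm red}$. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cC_d$ be the class of quotients of finite tensor products of algebras concentrated in degree zero and thin cyclic algebras of degree $\leq d$. Every algebra in the theorem lies in some $\cC_d$. By Lemma~\ref{lem:tame}, it suffices to show that the algebras in $\cC_d$ are tame. Each $\cC_d$ is closed under shifts. More precisely,
\begin{equation}\label{eq:shift}
\text{a shift of a thin cyclic $B$ of degree $d$ is a quotient of $B\otimes C$, for some $C\in\cC_{d-1}$.}
\end{equation}

The case $d\leq2$ is Proposition~\ref{prop:two}, so let $d\geq3$. We show by induction on $n$ that $B_1\otimes\cdots\otimes B_n\otimes C$ is tame whenever the $B_i$ are thin and cyclic of degree $d$, and $C\in\cC_{d-1}$. The case $n=0$ holds by induction on $d$.

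Put $Z=B_2\otimes\cdots\otimes B_n$. Let $\cG$ be the set of ideals $I\subset B_1$ such that $Z\otimes C\otimes B_1/I$ is tame for all $C\in\cC_{d-1}$. It satisfies the hypotheses of Lemma~\ref{lem:minimal}, by the argument following that lemma. Suppose $0\notin\cG$. Let $\fp$ be the prime that the lemma provides, and put $B=B_1/\fp$. By induction on $n$, we have $B\neq k$. Fix $C\in\cC_{d-1}$. We will show that $Z\otimes C\otimes B$ is tame, contradicting $\fp\notin\cG$.

In case (a) of Lemma~\ref{lem:dichotomy}, let $\phi$ be the form in question. Apply Proposition~\ref{prop:canonical} and Theorem~\ref{thm:descent}, with $Z\otimes C$ in place of $Z$. The first hypothesis of that theorem holds by the choice of $\fp$. By \eqref{eq:shift}, the algebra in the second hypothesis is a quotient of $Z\otimes C'\otimes B/\langle\phi\rangle$ with $C'\in\cC_{d-1}$. It is tame by the choice of $\fp$, since $\phi\neq0$.

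In case (b), apply Theorem~\ref{thm:pure}, again with $Z\otimes C$ in place of $Z$. We have $C\otimes S\in\cC_{d-1}$. So the first hypothesis holds by induction on $n$, and the second by the choice of $\fp$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AR}]
Let $A$ be the thin algebra. The ideal $I$ is finitely generated by Theorem~\ref{thm:main}. So the Rees algebra $\bigoplus I^nt^n$ is a finitely generated subalgebra of $A[t]$, and is thin. By the theorem again, the submodule $\bigoplus(N\cap I^nM)t^n$ of $\bigoplus I^nMt^n$ is finitely generated.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:minors}]
The subalgebra of $\Sym(V_1\otimes V_2)$ generated by $P=\lw^tV_1\otimes\lw^tV_2$ is thin. By Theorem~\ref{thm:main}, its $i$-th $\Tor$ over $\Sym(P)$ is a functor of finite length. Evaluation on a pair of even vector spaces is exact and commutes with tensor products. It therefore gives $\Tor_i^T(B,k)$ for a matrix of the corresponding size, and the degree bound follows. The other algebras in the statement are also thin, and the same argument applies to them.
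\end{proof}

\end{document}
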